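\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{expl}{Exploration process}
\numberwithin{equation}{section}

\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\wh}{\widehat}
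\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}

\title{Power laws and analyticity of the crossing probability\\ for planar fractal percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the form of the singularity of Mandelbrot's planar fractal percolation at its connectivity threshold $p_c$, for every subdivision number. There is an even integer $r\ge2$ such that the crossing probability is a convergent power series in $(p-p_c)^{1/r}$ to the right of $p_c$, the crossing probability after $n$ steps converges at rate $n^{-1/(r-1)}$ at $p_c$, and the logarithm of the characteristic length diverges as $(p_c-p)^{-(r-1)/r}$. The three amplitudes satisfy an exact relation. Outside a closed countable set, the crossing probability is real-analytic on $[p_c,1)$ and the convergence is exponentially fast. This settles a question of Klatt and Winter on the speed of convergence. We expect that $r=2$, but do not prove it.

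The proof adapts to clusters of removed squares the separation lemma for loop-soup clusters of Gao, Nolin and Qian. It yields a spectral gap for the linearization of an exact renormalization map, which we show to be holomorphic on a Banach space.
\end{abstract}

\tableofcontents

\section{Introduction}

Fractal percolation was introduced by Mandelbrot \cite{Man}. Fix an integer $N\ge2$ and $p\in[0,1]$. Cut $[0,1]^2$ into $N^2$ equal closed squares, keep each of them independently with probability $p$, and repeat the operation in every square that was kept. Let $\Mc_n$ be the set that remains after $n$ steps, and $\Mc:=\bigcap_n\Mc_n$. We denote by $\theta(p)$ the probability that a connected subset of $\Mc$ joins the left and right sides of $[0,1]^2$. We denote by $\theta_n(p)$ the probability that these sides are joined by a sequence of squares of $\Mc_n$ in which consecutive squares share a side. Then $\theta_n(p)\downarrow\theta(p)$.

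Chayes, Chayes and Durrett \cite{CCD} proved that $p_c:=\inf\{p:\theta(p)>0\}$ belongs to $(0,1)$, and that $\theta(p_c)>0$. A simpler proof of this jump was given by Dekking and Meester \cite{DM}. Broman and Camia showed that the size of the jump tends to $1$ as $N\to\infty$ \cite{BC08}, and that a jump occurs in a large class of scale-invariant models \cite{BC10}. We refer to \cite{KT} for a recent survey.

Beyond the jump, little is known about the transition. The function $\theta$ is non-decreasing and right-continuous, but we know of no published result giving a modulus of continuity at $p_c$, or even continuity on an interval to the right of $p_c$. Klatt and Winter \cite{KW} observe that classical finite-size scaling seems to fail for this model. They show that several rescaled geometric functionals of $\Mc_n$ converge exponentially fast, and they ask whether the percolation probabilities of $\Mc_n$ converge at a similar speed.

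Solvable relatives of the model suggest an answer. On hierarchical graphs, crossing probabilities obey a finite-dimensional recursion, and the collision of two fixed points produces an essential singularity of the correlation length, see e.g.\ \cite{HWN}. For the Brownian loop soup, the parameter of the associated conformal loop ensemble has a square-root singularity at the critical intensity \cite{SW}. Fractal percolation has neither a finite-dimensional recursion nor conformal invariance. In this paper, we show that its transition is nevertheless governed by one analytic equation in one real variable.

\subsection{Critical behavior}

For $p<p_c$ and $0<\delta<\theta(p_c)$, let
\[
n_\delta(p):=\min\{n:\theta_n(p)\le\theta(p_c)-\delta\}.
\]
This is the number of steps needed to see that $p$ is below the threshold, so $N^{n_\delta(p)}$ plays the role of a characteristic length. Our main result is the following.

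\begin{theorem}\label{thm:main}
For every $N\ge2$, there exist an even integer $r\ge2$ and constants $A_1,A_2,A_3>0$ with the following properties.
\begin{enumerate}[(i)]
\item On some interval $[p_c,p_c+\eps)$, $\theta(p)$ is a convergent power series in $(p-p_c)^{1/r}$, and
\[
\theta(p)-\theta(p_c)\sim A_1(p-p_c)^{1/r}\quad\text{as }p\downarrow p_c.
\]
\item As $n\to\infty$, we have $\theta_n(p_c)-\theta(p_c)\sim A_2\,n^{-1/(r-1)}$.
\item For every sufficiently small $\delta>0$, we have $n_\delta(p)\sim A_3(p_c-p)^{-(r-1)/r}$ as $p\uparrow p_c$.
\item The amplitudes satisfy
\[
A_3A_1^{r-1}=\frac{2\pi(r-1)}{r\sin(\pi/r)}\,A_2^{r-1}.
\]
\end{enumerate}
\end{theorem}

\subsection{Regularity above the threshold}

The same analysis applies at every point of the connected phase.

\begin{theorem}\label{thm:reg}
For every $N\ge2$, there is a countable and relatively closed set $\Sc\subset[p_c,1)$, containing $p_c$, such that the following holds for $p_0\in[p_c,1)$.
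\begin{itemize}
\item If $p_0\notin\Sc$, then $\theta$ is real-analytic near $p_0$, and $\theta_n(p_0)-\theta(p_0)$ decays exponentially in $n$.
\item If $p_0\in\Sc$, then (i) and (ii) of Theorem~\ref{thm:main} hold with $p_0$ in place of $p_c$, for some integer $r\ge2$ and some amplitudes depending on $p_0$.
\end{itemize}
\end{theorem}

In the connected phase, the answer to the question of \cite{KW} is therefore positive outside a countable set, and negative at $p_c$, where the speed is exactly a power of $n$.

\begin{remark}
Two points are left open. First, we do not identify $r$, which is the order of the first non-zero Taylor coefficient of an analytic function. We expect that $r=2$, in which case (iv) reads $A_1A_3=\pi A_2$. Second, we expect that $\Sc=\{p_c\}$, but we do not exclude further singular points.
\end{remark}

\subsection{Separation lemma}

We work with the clusters of removed squares, which we view as a soup. A change made in a small box is felt at a large scale only if two distinct clusters travel from the box to that scale. This is a four-arm event.

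Our treatment of this event comes from the work of Gao, Nolin and Qian \cite{GNQ} on the Brownian loop soup, which extends to clusters the separation lemmas going back to Kesten \cite{Kes}. Their idea has two parts. Clusters that end very close to each other are merged by the small loops of the next scale. Clusters that end apart can be prolonged at a bounded cost, by adding a few objects and making all other clusters small. We use both parts to prove Proposition~\ref{prop:sep}, a separation lemma that takes the form of an inequality between increasing functions. It holds uniformly in the content of the small box.

In \cite{GNQ}, separation is propagated by an iteration over scales. Here this iteration is replaced by the compactness of a transfer operator, and the outcome is a spectral gap. A spectral gap was derived from a separation lemma in \cite{LSW}, in order to prove that the Brownian intersection exponents are analytic. Our problem differs in that it is non-linear, and the leading eigenvalue equals $1$ at $p_c$. We handle the non-linearity by a polymer expansion of the kind used in constructive renormalization \cite{Bry,Dim}.

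\subsection{Organization of the paper}

Section~\ref{sec:prelim} contains notation and known facts. We introduce the transfer operator in Section~\ref{sec:op}. In Section~\ref{sec:sep}, we prove the separation lemma and deduce the spectral gap. The renormalization map is constructed in Section~\ref{sec:rg}, and both theorems are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

A \emph{square of level} $k\ge0$ is a set $N^{-k}(z+[0,1]^2)$ with $z\in\Zb^2$. Squares of level $0$ are called \emph{cells}, and $T_0:=[0,1]^2$. We use the words child, parent and ancestor for the inclusion of squares. For a square $T$, let $\wh T$ be the $5\times5$ block of squares of the same level centered on $T$. Two sets \emph{touch} if they intersect, and they \emph{overlap} if their interiors intersect. Distances are in the sup norm unless we say otherwise.

Each square in the plane is declared to be a \emph{hole} with probability $1-p$, independently. Then $\Mc_n$ is the union of the level-$n$ squares of $T_0$ that lie in no hole of level $1,\dots,n$. A \emph{chain} is a finite sequence of squares in which consecutive squares touch. The \emph{clusters} of a family of squares are its connected components for this relation. For $p<1$ and any point $x$,
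\begin{equation}\label{eq:cover}
\text{a.s., for infinitely many $k$, all the squares of level $k$ containing $x$ are holes.}
\end{equation}

Let $F$ be the indicator that no chain of holes of level $\ge1$ in $T_0$ joins the bottom and top sides of $T_0$. By planar duality, $\theta_n(p)$ is the expectation of $F$ when only the levels $1,\dots,n$ are used. Two holes that touch share a vertex of a grid, and by \eqref{eq:cover} this vertex is a.s.\ interior to the union of the holes. Hence chains correspond to paths avoiding $\Mc$, and $\theta(p)=\Eb[F]$.

We will use the Harris--FKG and BK inequalities \cite{Gri}, and the following classical result.

\begin{theorem}[\cite{CCD,DM}]\label{thm:ccd}
We have $0<p_c<1$ and $\theta(p_c)>0$. If $p\ge p_c$ and the plane is tiled by independent copies of $\Mc$, then every rectangle with integer vertices is crossed in its long direction with positive probability.
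\end{theorem}

From now on, we fix $p_0\in[p_c,1)$. Unless we say otherwise, probabilities refer to the parameter $p_0$, and $\mu$ denotes the corresponding product measure. Constants $c,C>0$ may depend on $N$ and $p_0$, and may change from line to line.

\begin{lemma}\label{lem:dust}
Let $W$ be a bounded set and $\eta>0$. With positive probability, no chain of holes that touches $W$ has diameter greater than $\eta$. Moreover, in any fixed family of squares, the number of clusters of holes that touch $W$ and have diameter greater than $\eta$ has finite moments of all orders.
\end{lemma}

\begin{proof}
Choose $k$ with $5N^{-k}<\eta$. For each level-$k$ square $T$ touching $W$, require that no hole of level $\le k$ touches $\wh T$, and that no chain of holes of level $>k$ joins $T$ to $\partial\wh T$. These events are decreasing, and they have positive probability by Theorem~\ref{thm:ccd}, FKG and scaling. The first claim follows by FKG, and the second one then follows by BK.
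\end{proof}

By scaling, the lemma holds with the same constants for the holes of level $\ge k$, when lengths are multiplied by $N^{-k}$.

As a first application, every square $S\subset T_0$ of level $k\ge1$ satisfies
\begin{equation}\label{eq:piv}
\Pb(\text{changing the state of $S$ changes $F$})>0.
\end{equation}
Indeed, it suffices that the other level-$k$ squares in the column of $S$ be holes, and that the remaining holes form clusters of diameter less than $N^{-k}$.

\begin{expl}\label{expl}
We are given an enumerated family of squares, some of which are called \emph{sources}. At each step, we reveal the state of the first unrevealed square that is a source or touches a revealed hole. In the limit, we have revealed the clusters of the sources that are holes. Conditionally on the outcome, the unrevealed squares have their original product law, and those in the family touch no revealed hole. In particular, Lemma~\ref{lem:dust} still applies to the unrevealed holes.
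\end{expl}

\section{The transfer operator}\label{sec:op}

\subsection{Test functions}

Let $D$ be a finite union of cells, and let $\Omega_D$ be the set of all families of squares of level $\ge1$ contained in $D$. We need to record the effect of $\xi\in\Omega_D$ on connections at larger scales. This effect depends on the larger holes that overlap $D$, and on the position of the lateral sides of the square to be crossed.

\begin{definition}
A \emph{type} for $D$ is a pair $\tau=(\sigma,U)$, where $U$ is the union of the cells of $D$ lying in a vertical strip with integer sides, and $\sigma$ is a set of cells of $U$. It is a \emph{bulk} type if $U=D$. Write $\xi|_U$ for the squares of $\xi$ contained in $U$.

Two configurations $\xi,\xi'\in\Omega_D$ are \emph{$\tau$-equivalent} if, for every family $\zeta$ of squares not overlapping $D$, the clusters of $\zeta\cup\sigma\cup\xi|_U$ and those of $\zeta\cup\sigma\cup\xi'|_U$ induce the same partition of $\zeta\cup\sigma$. We let $X_\tau(D)$ be the space of bounded Borel functions on $\Omega_D$ that are constant on $\tau$-equivalence classes.
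\end{definition}

For instance, $F\in X_\tau(\wh T_0)$ if $U$ is the column of $T_0$ and $\sigma$ consists of the two cells just above and below $T_0$.

These spaces are stable under zooming in. Let $D'\subset D$ be a union of level-$n$ squares, and freeze all squares except those of level $>n$ in $D'$. After rescaling by $N^n$, a function of $X_\tau(D)$ becomes a function of $X_{\tau'}(D')$. Here the \emph{induced type} $\tau'=(\sigma',U')$ is defined as follows: $U'$ is the union of the level-$n$ squares of $D'$ lying in $U$, and $\sigma'$ consists of those which are covered by $\sigma$ or by a hole of level $\le n$. This is immediate from the definition, after cutting the larger holes into level-$n$ squares. Note that $\tau'$ depends only on $\tau$ and on the holes of level $\le n$.

Let $X$ be the finite direct sum, over all types $\tau$ for $\wh T_0$, of the spaces $X_\tau(\wh T_0)$ modulo constants. It is a Banach space for the norm $\|f\|:=\sum_\tau\sup_{\xi,\xi'}|f_\tau(\xi)-f_\tau(\xi')|$. Let $X_0$ be the sum over the bulk types.

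For real $f,f'\in X$, we write $f\succeq f'$ if each component of $f-f'$ is increasing for inclusion. Let $\psi(f)$ be the sum over $\tau$ of the value of $f_\tau$ at the full configuration minus its value at the empty one. Then $\psi(f)=\|f\|$ whenever $f\succeq0$.

Let $T$ be a square of level $n$ with $\wh T\subset\wh T_0$. Let $\omega_T$ consist of the holes of level $\ge1$ in $\wh T_0$, except those of level $>n$ in $\wh T$. We use the subscript $T$ on a configuration $\xi$ or a square $V$ for its image under the homothety that maps $T_0$ onto $T$. Define $\Ac_T:X\to X$ by
\begin{equation}\label{eq:AT}
(\Ac_Tf)_{\tau'}(\xi):=\sum_\tau\Eb\big[f_\tau(\omega_T\cup\xi_T);\ \tau\text{ induces }\tau'\text{ on }\wh T\,\big].
\end{equation}
We have $\Ac_V\Ac_T=\Ac_{V_T}$. The \emph{transfer operator} $\Ac$ is the sum of $\Ac_T$ over the children $T$ of $T_0$. Thus $\Ac^n$ is the sum of $\Ac_T$ over the level-$n$ squares $T\subset T_0$.

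The operators $\Ac_T$ preserve $X_0$ and the order. If $f\succeq0$, then restricting the expectation in \eqref{eq:AT} to an event that does not depend on $\xi$ gives a smaller element for $\succeq$.

\subsection{Compactness}

The next proof follows the classical argument showing that a product of two strong Feller kernels is ultra Feller.

\begin{lemma}\label{lem:compact}
The operator $\Ac^2$ is compact on $X$.
\end{lemma}

\begin{proof}
Fix a child $T$ of $T_0$ and a type $\tau=(\sigma,U)$. Consider the clusters of $\sigma\cup\omega_T|_U$ that touch $\wh T$ and that either touch $\partial\wh T_0$ or contain a cell of $\sigma$. They have diameter at least $1$, so a.s.\ there are finitely many of them. The $\tau$-class of $\omega_T\cup\xi_T$ depends on $\xi$ only through the partition that $\xi_T$ induces on these clusters. This partition is already induced by a finite subset of $\xi$.

Enumerate the finite configurations as $\xi^1,\xi^2,\dots$, and let $j(\omega_T,\xi)$ be the first index that induces the same partition as $\xi$. For a.e.\ $\omega_T$, it is bounded in $\xi$ by some $J(\omega_T)<\infty$.

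Let $(f^n)$ be a uniformly bounded sequence. Along a subsequence, the random variables $f^n_\tau(\omega_T\cup\xi^j_T)$ converge weakly in $L^2$ for all $j,T,\tau$. Splitting \eqref{eq:AT} according to the value of $j(\omega_T,\xi)$, we see that $\Ac f^n$ converges pointwise to some $f\in X$. With $u^n:=\Ac f^n-f$, we get
\[
\|\Ac u^n\|\le2\sum_{T,\tau}\Eb\Big[\max_{j\le J(\omega_T)}|u^n_\tau(\omega_T\cup\xi^j_T)|\Big]\longrightarrow0
\]
by dominated convergence.
\end{proof}

\subsection{Boundary case}

We now show that the lateral sides of the square do not contribute to the leading spectrum.

\begin{lemma}\label{lem:bdy}
The operator induced by $\Ac$ on $X/X_0$ has spectral radius less than $1$.
\end{lemma}

\begin{proof}
We turn the picture so that the side of the strip is the horizontal axis, with the strip above it. For a square $T$ standing on the axis, let $B_T$ be the part of $\wh T$ above the axis, and call the union of its left, top and right sides its \emph{arch}.

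Let $T\subset T_0$ stand on the axis, and let $T_i$ be its ancestor of level $i$. Consider the holes contained in $B_{T_0}$ but not in $B_T$. A cluster of such holes is \emph{crossing} if it touches $B_T$ and the arch of $B_{T_0}$. Let $E_T$ be the event that there are two crossing clusters, and let $b_n$ be the sum of $\Pb(E_T)$ over such squares $T$ of level $n$.

The norm of $\Ac^{n+4}$ on $X/X_0$ is at most $Cb_n$. Indeed, a term $\Ac_Sf_\tau$, with $S$ of level $n+4$, has a non-bulk component only if a side of $U$ cuts $\wh S$. In that case $\wh S\cap U\subset B_T$ for a square $T$ of level $n+3$ standing on this side, and each $T$ arises boundedly many times. The integrand in \eqref{eq:AT} is constant unless two distinct clusters of diameter at least $1$ touch $\wh S\cap U$. Restrict them to $B_{T_3}$, and replace $\sigma$ and the holes of level $\le3$ by the level-$3$ squares that they cover. The law of the resulting configuration has a bounded density with respect to $\mu$, and a rescaled copy of an event counted in $b_n$ occurs. It therefore suffices to prove that $\liminf b_n=0$.

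\smallskip
\textbf{Step (1)}. If all the level-$i$ squares of $B_{T_{i-1}}$ outside $B_{T_i}$ are holes, they merge all the crossing clusters. This has probability at least some $c_0>0$, independently for different $i$. Hence, for $T$ of level $n$ and with the convention $\Pb(E_{T_0})=1$,
\begin{equation}\label{eq:ring}
\Pb(E_T)\le(1-c_0)^{n-i}\,\Pb(E_{T_i}),\qquad 0\le i\le n.
\end{equation}
Fix $k$ with $N^k\ge8$ and $\beta:=6(1-c_0)^k<1$. An index $i\ge1$ is \emph{central} for $T$ if $B_{T_{ik}}$ does not touch the vertical sides of $T_{(i-1)k}$. Given $T_{(i-1)k}$, at most $6$ choices of $T_{ik}$ are not central. If $i$ is central, then a square of level $\le(i-1)k$ above the axis that touches $B_{T_{ik}}$ contains it.

Let $\wt b_j$ be the sum of $\Pb(E_T)$ over the squares $T$ of level $jk$ for which $j$ is central, and let $\wt b_0:=1$. Decomposing according to the last central index, \eqref{eq:ring} gives $b_{nk}\le\sum_{j\le n}\beta^{n-j}\,\wt b_j$. We are left to show that $\wt b_j\to0$.

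\smallskip
\textbf{Step (2)}. Let $T$ be counted in $\wt b_j$. The axis contains two segments between $B_T$ and the arch of $B_{T_0}$. Call a crossing cluster \emph{one-sided} if it misses one of them, and let $e_T$ be the expected number of one-sided clusters. Two disjoint clusters cannot both touch the arch and the two segments, because $K_{3,3}$ is not planar. So there is a one-sided cluster on $E_T$.

We claim that $\sum_Te_T\le C$. Run Exploration process~\ref{expl} from a single source $S$, and suppose that $S$ is the first square of a one-sided cluster $C_S$ in the enumeration. No unrevealed square of level $\le(j-1)k$ touches $B_T$. By Lemma~\ref{lem:dust}, with conditional probability at least $c$, all the level-$jk$ squares of $B_T$ are holes, and the other unrevealed holes form no chain of diameter greater than $N^{-jk}/2$ touching $B_T$. Then $C_S$ is the only crossing cluster, so these events are disjoint for different $S$. Moreover, among all the holes of $B_{T_0}$, there is then a cluster of diameter at least $1$ whose trace on the axis has an extremity within distance $3N^{-jk}$ of $T$. The expected number of such clusters is finite, and each of them accounts for boundedly many $T$. This proves the claim.

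\smallskip
\textbf{Step (3)}. Condition again on $C_S$, and let $i<j$ be central. No unrevealed square of level $\le(i-1)k$ touches $B_{T_{ik}}$. Thus a second crossing cluster contains a chain of level $>(i-1)k$ from $B_{T_{ik+1}}$ to the arch of $B_{T_{ik}}$. By Lemma~\ref{lem:dust}, the probability that such a chain exists is at most $1-c_1$, for some $c_1>0$. This event depends only on the squares contained in $T_{(i-1)k}$ and not in $B_{T_{ik+1}}$, so we have independence for indices at mutual distance at least $2$.

It follows that $\Pb(E_T)\le(1-c_1)^{(m-1)/2}e_T$ if $T$ has at least $m$ central indices. There are at most $(jN^k+1)^m6^j$ other squares $T$. By \eqref{eq:ring} with $i=0$,
\[
\wt b_j\le C(1-c_1)^{(m-1)/2}+(jN^k+1)^m\beta^j.
\]
We conclude by letting $j\to\infty$, and then $m\to\infty$.
\end{proof}

\section{Separation lemma}\label{sec:sep}

\subsection{Separated clusters}

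We first define reference elements of $X_0$. Let $S\subset T_0$ be a square of level $3$. Consider the holes of level $\ge0$ in $\wh T_0$, except those of level $>3$ in $\wh S$. Run Exploration process~\ref{expl} with all the squares that touch $\wh S$ as sources, and let $\Xc$ be the set of revealed holes. It determines an induced bulk type on $\wh S$.

Finitely many clusters of $\Xc$ touch $\partial\wh T_0$. The \emph{trace} of such a cluster is the closure of its intersection with $\partial\wh T_0$. We gather these clusters into \emph{groups}, by taking the transitive closure of the relation that two traces intersect. The \emph{quality} $Q(\Xc)>0$ is the smallest distance between the traces of two distinct groups, with $Q(\Xc):=\infty$ if there are fewer than two groups.

Now regard each group as connected, and let $Z(\Xc,\xi)$ be the number of pairs of groups that are connected to each other in $\Xc\cup\xi_S$. For $\delta\ge0$, set
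\[
(g_\delta)_{\tau'}(\xi):=\sum_S\Eb\big[Z(\Xc,\xi);\ Q(\Xc)\ge\delta,\ \Xc\text{ induces }\tau'\big],\qquad g:=g_0.
\]
These are increasing elements of $X_0$. By Lemma~\ref{lem:dust} and dominated convergence, $\|g-g_\delta\|\to0$ as $\delta\to0$.

The first half of the separation argument says that only the groups matter at larger scales.

\begin{lemma}\label{lem:upper}
For every real $f\in X_0$, we have $-C\|f\|\,g\preceq\Ac^6f\preceq C\|f\|\,g$.
\end{lemma}

\begin{proof}
Fix a bulk type $\tau=(\sigma,\wh T_0)$ and squares $T,S\subset T_0$ of level $3$, and consider $\Ac_S\Ac_Tf_\tau$. In $\wh T$, replace $\sigma$ and the holes of level $\le3$ by the level-$3$ squares that they cover, and rescale. This gives a configuration as in the definition of $\Xc$, whose law has a bounded density with respect to $\mu$.

The box $\wh T$ has side less than $1$, so it contains no cell of $\sigma$. Hence the integrand $f_\tau$ depends on $\xi$ only through the partition induced on the clusters of $\Xc$ that touch $\partial\wh T$. The holes of level $>3$ outside $\wh T$ are independent of $\Xc$. By \eqref{eq:cover}, applied at a common point of two traces, they a.s.\ connect the clusters within each group. So the integrand depends only on the partition induced on the groups.

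When $\xi$ increases and this partition changes, $Z(\Xc,\xi)$ increases by at least $1$. Therefore $\|f\|Z(\Xc,\xi)\pm f_\tau$ is increasing in $\xi$. It remains to integrate, and to sum over $\tau$, $T$ and $S$.
\end{proof}

The second half says that separated groups can be attached to any place where a function is sensitive.

\begin{proposition}[Separation lemma]\label{prop:sep}
Let $\tau=(\sigma,U)$ be a type, and let $f\in X_\tau(\wh T_0)$ be increasing. Let $T$ be a square such that $\wh T$ is contained in $U$ and in the interior of $\wh T_0$. Suppose that $\Ac_{T^+}f\ne0$ for some child $T^+$ of $T$. Then there is a square $V$, touching the boundary of no cell and with $\wh V\subset\wh T$, such that for every $\delta>0$,
\[
\Ac^3\Ac_Vf\succeq c\,g_\delta\quad\text{for some }c=c(f,T,\delta)>0.
\]
\end{proposition}

\begin{proof}
Let $j$ be the level of $T$. We ignore the squares outside $U$, which do not affect $f$.

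\smallskip
\textbf{Step (1)}. Run Exploration process~\ref{expl} in $\omega_T$. The sources are the squares that touch $\partial\wh T_0$ or a cell of $\sigma$, and the squares of level $\le j$ that touch $\wh T$. Let $\Yc$ consist of $\sigma$ and of the revealed holes. Given $\Yc$, the value of $f$ depends only on which clusters of $\Yc$ are connected by the other holes.

Finitely many clusters of $\Yc$ touch $\wh T$. Take the closures of their intersections with $\wh T$, and merge those that intersect. This gives disjoint compact sets $G_1,\dots,G_m\subset\wh T$. In the interior of $\wh T$, the set covered by $\Yc$ agrees with a finite union of squares. So the closures of two distinct clusters can meet only on $\partial\wh T$. By \eqref{eq:cover}, the clusters that make up one $G_i$ are a.s.\ connected by arbitrarily small holes of $\wh T$, which lie outside $\wh{T^+}$.

Let $f_-$ be the value of $f$ when only these connections are made, and $f_+$ its value when all the $G_i$ are connected. Whatever configuration is placed in $\wh{T^+}$, we have $f_-\le f\le f_+$. Since $\Ac_{T^+}f\ne0$, we have $f_-<f_+$ with positive probability. We work on this event.

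\smallskip
\textbf{Step (2)}. Join the two sets $G_i$ that are closest in Euclidean distance by a shortest segment. This segment lies in $\wh T$ and avoids the other sets. Replace the two sets by their union with the segment, and repeat. We stop just before the first merging that increases the value of $f$, say from $f_0$ to $f_1>f_0$.

We keep the notation $G_i$ for the current sets, and let $x_1\in G_1$ and $x_2\in G_2$ be the endpoints of the next segment. By minimality, the open disk with diameter $[x_1,x_2]$ meets no $G_i$. Its intersection $\Delta$ with the interior of $\wh T$ is an open convex set that has $x_1$ and $x_2$ on its boundary. Choose a square $V$, touching the boundary of no cell, with $\wh V\subset\Delta$. There are countably many choices, so we may restrict to an event of positive probability on which $V$ is deterministic. Let $v$ be its level.

\smallskip
\textbf{Step (3)}. Let $S\subset V$ have level $v+3$. In $\wh V$, perform a rescaled copy of the exploration that defines $\Xc$, using the squares of level $\ge v$. None of these squares has been revealed yet. Suppose that $Q(\Xc)\ge\delta$. The number of groups is then bounded in terms of $\delta$. Label them measurably, and fix two labels, corresponding to groups $H_1$ and $H_2$.

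Let $\delta':=\delta N^{-v}$, and fix a finite set that is $\delta'/10$-dense along $\partial\wh V$. For each pair $(y_1,y_2)$ of distinct points of this set, fix two disjoint arcs from $x_i$ to $y_i$, which lie in $\Delta\setminus\wh V$ except for their endpoints. Select $y_i$ within distance $\delta'/10$ of the trace of $H_i$, and prolong the $i$-th arc along $\partial\wh V$ to a point of this trace. For $i=1,2$, let $G_i'$ be the union of $G_i$, the $i$-th arc and the trace of $H_i$.

The sets $G_1',G_2',G_3,\dots,G_m$ and the traces of the other groups are at mutual distance at least $4\eta$. Here $\eta\in(0,N^{-v-3})$ can be chosen depending only on $\Yc$ and $\delta$, since only finitely many pairs of arcs are used. Fix a level whose squares have side at most $\eta$. We require the following of the unrevealed squares of $\omega_S$.
\begin{itemize}
\item All the squares of this level that lie in $\wh T$, do not lie in $\wh V$, and touch one of the arcs or one of the segments added in Step (2), are holes.
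\item No chain formed by the other unrevealed holes of level $>j$ touches $\wh T$ and has diameter greater than $\eta$.
\end{itemize}
The first condition involves a bounded number of squares. By Lemma~\ref{lem:dust}, both conditions hold with conditional probability at least some $c(\Yc,\delta)>0$.

\smallskip
\textbf{Step (4)}. Assume that they hold, and call the holes in the second condition, together with the unrevealed holes of level $\le j$, the \emph{remaining} holes. An unrevealed square of level $\le j$ is at distance at least $N^{-j}$ from $\wh T$. So every cluster of remaining holes that touches $\wh T$ has diameter at most $\eta$. The remaining holes touch $\Yc$ only in $\wh T$, they touch $\Xc$ only on $\partial\wh V$, and they do not touch $\wh S$.

Hence they create no connection between the sets listed in Step (3). On the other hand, by \eqref{eq:cover}, each $G_i$ and each group of $\Xc$ is a.s.\ connected, and $G_i$ is connected to $H_i$ for $i=1,2$. It follows that for every $\xi$,
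\[
f(\omega_S\cup\xi_S)=f_0+(f_1-f_0)\,\mathbf 1\{H_1\text{ and }H_2\text{ are connected in }\Xc\cup\xi_S\},
\]
where groups are regarded as connected. No hole of level $<v$ overlaps $\wh V$, so the type induced on $\wh S$ is the one determined by $\Xc$.

We restrict the expectation \eqref{eq:AT} defining $\Ac_Sf$ to this event, and integrate over $\Xc$ and $\Yc$. Averaging over the boundedly many pairs of labels and summing over $S$ gives the result.
\end{proof}

\subsection{Spectral gap}

Let $\lambda=\lambda(p_0)$ be the spectral radius of $\Ac$ on $X$. We define a functional $\chi$ by
\[
\chi(f):=\sum_\tau\sum_{S\text{ child of }T_0}\big(\Eb[f_\tau\mid S\text{ is a hole}]-\Eb[f_\tau\mid S\text{ is not a hole}]\big).
\]
The proof of the next result is in the spirit of the Krein--Rutman theorem \cite{KR}.

\begin{proposition}\label{prop:gap}
Suppose that $\lambda\ge1$. Then $\lambda$ is an algebraically simple eigenvalue of $\Ac$, and the rest of the spectrum lies in a disk of smaller radius. We have $\lambda^{-n}\Ac^nf\to\varphi(f)h$, where $h\succeq0$ and $\varphi$ is non-negative on increasing functions. Moreover, $\varphi(F)<0$ and $\chi(h)>0$.
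\end{proposition}

\begin{proof}
By Lemma~\ref{lem:compact}, the non-zero spectrum consists of isolated eigenvalues of finite multiplicity. By Lemma~\ref{lem:bdy}, those of modulus at least $1$ are the same, with multiplicities, on $X$ and on $X_0$. We work on $X_0$ in the first three steps.

\smallskip
\textbf{Step (1)}. Lemma~\ref{lem:upper} gives $\|\Ac^{n+6}\|\le C\psi(\Ac^ng)$, and thus
\[
\|(z-\Ac)^{-1}\Ac^6\|\le C\,\psi\big((|z|-\Ac)^{-1}g\big),\qquad|z|>\lambda.
\]
So $\lambda$ is a pole of the resolvent, and its order $m$ is maximal among the poles on the circle $|z|=\lambda$. The operator $B:=\lim_{z\downarrow\lambda}(z-\lambda)^m(z-\Ac)^{-1}$ is non-zero, preserves the order, and satisfies $\Ac B=B\Ac=\lambda B$. By Lemma~\ref{lem:upper} again, $Bg\ne0$. Set $\varphi:=\psi\circ B$. It is non-negative on increasing functions, $\varphi\circ\Ac=\lambda\varphi$, and $\varphi(g_\delta)>0$ for small $\delta$.

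\smallskip
\textbf{Step (2)}. Let $h\ne0$ be any increasing eigenfunction for $\lambda$. For a square $V$ of level $v$, set $w(V):=\lambda^{-v}\varphi(\Ac_Vh)\ge0$. This set function is additive under subdivision. We claim that
\begin{equation}\label{eq:inside}
w(V)>0\text{ for some square $V$ contained in the interior of }T_0.
\end{equation}
Since $\Ac^2h\ne0$, Proposition~\ref{prop:sep} provides a square $V$, touching the boundary of no cell, with $w(V)>0$. The identity $h=\lambda^{-n}\Ac^nh$ gives $w(V)=\sum_Tw(V_T)$, where $T$ ranges over the level-$n$ squares of $T_0$. Each $V_T$ is either in the interior of $T_0$, or at a distance between $cN^{-n}$ and $2N^{-n}$ from $T_0$. The squares of the second kind do not overlap when $n$ runs over a sparse arithmetic progression, and their total mass is finite. So they cannot carry the mass $w(V)$ for every $n$, and \eqref{eq:inside} follows.

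In particular, $\varphi(h)=w(T_0)>0$. If $m\ge2$, then $B^2=0$, and $h=Bg$ satisfies $\varphi(h)=0$. Hence $m=1$.

\smallskip
\textbf{Step (3)}. Let $\Pi$ be the spectral projection associated with the circle $|z|=\lambda$. Let $Y$ be the finite-dimensional space of real elements in its range, and $Y_+$ the closed cone of increasing elements of $Y$. All the poles on the circle are simple, so $\lambda^{-n}\Ac^n\to\Pi$ along a subsequence. Hence $\Pi$ preserves the order, $\Ac$ maps $Y_+$ bijectively onto itself, and the powers of $\Ac/\lambda$ on $Y$ are bounded and have bounded inverses. Applying $\Pi$ to Lemma~\ref{lem:upper}, we see that $\Pi g$ is interior to $Y_+$. So is $\Pi g_\delta$ for small $\delta$.

Let $f\in Y_+\setminus\{0\}$. The Ces\`aro averages of $\lambda^{-j}\Ac^jf$ converge to an increasing eigenfunction $h$, and $h\ne0$ because $\psi(\lambda^{-j}\Ac^jf)$ is bounded from below. By \eqref{eq:inside} and additivity, there is a square $T$ with $\wh T\subset T_0$ and a child $T^+$ such that $\Ac_{T^+}h\ne0$. Hence $\Ac_{T^+}\Ac^jf\ne0$ for some $j$. Proposition~\ref{prop:sep} now gives a square $V\subset T_0$, and therefore
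\begin{equation}\label{eq:dom}
\Ac^nf\succeq c\,g_\delta\quad\text{for some $n$ and some }c=c(f,\delta)>0.
\end{equation}
Applying $\Pi$, we find that $\Ac^nf$ is interior to $Y_+$, and hence so is $f$. A closed cone that contains no line, and whose non-zero points are all interior, has dimension one. This proves the statements on the spectrum, and the convergence follows on all of $X$, after normalizing and extending $\varphi$.

\smallskip
\textbf{Step (4)}. Let $T$ be a level-$3$ square with $\wh T\subset T_0$. By \eqref{eq:piv}, $\Ac_{T^+}(-F)\ne0$ for each child $T^+$. Proposition~\ref{prop:sep} gives $\Ac^n(-F)\succeq cg_\delta$ for some $n$, so $\varphi(F)<0$.

Finally, $f:=\Ac_T(-F)$ belongs to $X_0$, and $\chi(\Ac^6f)>0$ by \eqref{eq:piv}. Lemma~\ref{lem:upper} implies that $\chi(g)>0$, so that $\chi(g_\delta)>0$ for small $\delta$. Then \eqref{eq:dom}, applied to $h$, gives $\chi(h)>0$.
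\end{proof}

\section{A holomorphic renormalization map}\label{sec:rg}

\subsection{Polymer activities}

A \emph{polymer} is a finite non-empty set $P$ of cells that is connected for the relation ``$\wh T$ and $\wh{T'}$ overlap''. Let $\wh P:=\bigcup_{T\in P}\wh T$. Two polymers are \emph{compatible} if the sets $\wh P$ and $\wh{P'}$ do not overlap. Let $\ell(P)$ be the minimal length of a connected polygonal set that touches all the cells of $P$. For a universal constant $C_0$, the following facts are elementary.
\begin{itemize}
\item We have $|P|\le C_0(\ell(P)+1)$ and $\ell(P)\le C_0|P|$.
\item If a polymer $P$ is the union of $j$ polymers $P_i$, then $\ell(P)\le\sum_i\ell(P_i)+C_0j$.
\item At most $e^{C_0(l+1)}$ polymers with $\ell(P)\le l$ contain a given cell.
\end{itemize}

For a complex measure $\nu$ on $\Omega_D$ with total mass zero, set
\[
\|\nu\|:=\max_\tau\sup\{|\nu(f)|:f\in X_\tau(D),\ |f|\le1\}.
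\]
Let $\Nc_D$ be the Banach space obtained by taking the quotient by the null space and completing. Through the pairing $\nu(f):=\sum_\tau\nu(f_\tau)$, the space $\Nc_{\wh T_0}$ is a closed subspace of the dual of $X$, with an equivalent norm.

An \emph{activity} is a translation-invariant family $K=(K(P))_P$ with $K(P)\in\Nc_{\wh P}$. For a large constant $\kappa$, let $\Bc$ be the Banach space of activities with
\[
\|K\|:=\sup_Pe^{\kappa\ell(P)}\|K(P)\|<\infty.
\]
An activity describes the following perturbation of the law of the holes of level $\ge1$:
\begin{equation}\label{eq:exp}
\sum_{\{P_i\}}\Big(\bigotimes_iK(P_i)\Big)\otimes\mu.
\end{equation}
The sum is over the finite families of compatible polymers, including the empty one, and $\mu$ acts on the squares outside the sets $\wh P_i$.

Given $k\ge0$ and $t_1,\dots,t_k$, we use the parameter $p_0+t_i$ at each level $i\le k$, and a copy of \eqref{eq:exp} scaled by $N^{-k}$ for the levels $>k$. Let $\Theta_k(K;t_1,\dots,t_k)$ be the resulting integral of $F$. A term vanishes if one of the scaled sets $\wh P_i$ does not overlap $T_0$, because $K(P_i)$ has mass zero. The other terms are absolutely summable, by the product bound \eqref{eq:prod} below. In particular,
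\[
\Theta(K):=\Theta_0(K)=\theta(p_0)+\sum_{P:\,T_0\subset\wh P}K(P)(F)
\]
is a continuous affine function on $\Bc$.

\begin{proposition}\label{prop:rg}
For $\kappa$ large enough, there is a holomorphic map $(K,t)\mapsto\Rc_t(K)\in\Bc$, defined near the origin of $\Bc\times\Cb$ and real for real arguments, such that $\Rc_0(0)=0$ and
\begin{equation}\label{eq:rg}
\Theta_k(K;t_1,\dots,t_k)=\Theta_{k-1}(\Rc_{t_k}(K);t_1,\dots,t_{k-1}).
\end{equation}
Let $\Lc$ be the derivative of $\Rc_0$ at $0$. If $\lambda<1$, then $\Lc$ has spectral radius less than $1$. If $\lambda\ge1$, then $\lambda$ is a simple eigenvalue of $\Lc$, and the rest of the spectrum lies in a smaller disk. In that case, there are a real eigenvector $v$ and a constant $a>0$ such that
\begin{equation}\label{eq:signs}
\Theta(v)-\Theta(0)=1,\qquad\lambda^{-n}\Lc^n\,\partial_t\Rc_t(0)\big|_{t=0}\longrightarrow av.
\end{equation}
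\end{proposition}

\begin{proof}
\textbf{Step (1)}. We scale $K$ so that its polymers are made of level-$1$ squares, and call them \emph{fine}. If a fine polymer $P$ is contained in a $2\times2$ block, let $\phi(P)$ consist of the parent of its lexicographically first square. Otherwise, let $\phi(P)$ be the set of all the parents of its squares. Then $\phi(P)$ is a polymer, $\wh P\subset\wh{\phi(P)}$, and $\ell(\phi(P))\le\ell(P)/N$, where $\ell(P)$ is measured in fine units.

With parameter $p_0+t$, the state of a level-$1$ square $S$ has law $\mu_S+t\nabla_S$, where $\nabla_S$ is the Dirac mass at ``not a hole'' minus the Dirac mass at ``hole''. For a polymer $P'$, define
\begin{equation}\label{eq:R}
\Rc_t(K)(P'):=\sum_{\{P_i\},\,J}\Big(\bigotimes_iK(P_i)\Big)\otimes\Big(\bigotimes_{S\in J}t\nabla_S\Big)\otimes\mu.
\end{equation}
The sum is over the compatible families of fine polymers $\{P_i\}$ and the sets $J$ of level-$1$ squares such that $P'$ is the union of the sets $\phi(P_i)$ and of the parents of the squares of $J$. The measure $\mu$ acts on the remaining squares of $\wh{P'}$. Each term has mass zero.

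To bound a term, fix $f\in X_\tau(\wh{P'})$ and the states of the level-$1$ squares. This determines an induced type on each $\wh P_i$, and $f$ is a test function of that type in each of the corresponding variables. Integrating these variables one after the other, we see that the norm of the term is at most
\begin{equation}\label{eq:prod}
(2|t|)^{|J|}\prod_i\|K(P_i)\|.
\end{equation}
In particular, the products are well defined on the completed spaces.

Now expand the product of the measures $\mu_S+t\nabla_S$, multiply by the fine version of \eqref{eq:exp}, and sort the terms according to the connected components of the union of the sets $\phi(P_i)$ and of the parents of $J$. Since $\wh P\subset\wh{\phi(P)}$, fine polymers attached to different components are automatically compatible. So the sum factorizes over the components, and we obtain \eqref{eq:exp} with $\Rc_t(K)$ in place of $K$. This proves \eqref{eq:rg}, the rearrangement being justified by the next step.

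\smallskip
\textbf{Step (2)}. A compatible family is determined by its union. So \eqref{eq:R} has at most $e^{C_1(\ell(P')+1)}$ terms, where $C_1$ depends only on $N$. Consider a term with $j\ge1$ polymers and squares of $J$ in total. We have $\ell(P')\le\sum_i\ell(P_i)/N+C_0j$. If $\|K\|\le\eps$ and $2|t|\le\eps$, then \eqref{eq:prod} is at most
\[
\eps^je^{-\kappa\sum_i\ell(P_i)}\le\big(\eps e^{\kappa NC_0}\big)^je^{-2\kappa\ell(P')}.
\]
Take $\kappa>\max(C_1,2C_0)$ and $\eps=e^{-\kappa NC_0}$. Then $e^{\kappa\ell(P')}\|\Rc_t(K)(P')\|\le e^{C_1-(\kappa-C_1)\ell(P')}$. Each coordinate is a polynomial in $(K,t)$, so $\Rc$ is a uniform limit of polynomial maps. Hence it is holomorphic.

\smallskip
\textbf{Step (3)}. The operator $\Lc$ consists of the terms of \eqref{eq:R} with one polymer and $J=\emptyset$. It preserves the subspace $\Bc_1\simeq\Nc_{\wh T_0}$ of activities supported on single cells, and on this subspace $(\Lc\nu)(f)=\nu(\Ac f)$.

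On $\Bc/\Bc_1$, its spectral radius is zero. Indeed, a polymer with $\ell(P)<1$ lies in a $2\times2$ block. So if $P'=\phi^n(P)$ is not a single cell, then $\ell(P)\ge l:=\max(N^{n-1},N^n\ell(P'))$. Moreover, $P$ contains one of the $N^{2n}$ descendants of any given cell of $P'$. Therefore
\[
e^{\kappa\ell(P')}\|\Lc^nK(P')\|\le CN^{2n}e^{\kappa l/2}e^{-(\kappa-C_0)l}\|K\|\le CN^{2n}e^{-cN^{n-1}}\|K\|.
\]

The statements on the spectrum now follow from Proposition~\ref{prop:gap}. When $\lambda\ge1$, we have $\lambda^{-n}\Lc^n\nu\to\nu(h)\varphi$ on $\Bc_1$, and in particular $\varphi\in\Bc_1$. The quantity $\Theta(\varphi)-\Theta(0)$ is a sum of values of $\varphi$ at decreasing functions, one of which is $F$. So it is negative, and we let $v$ be the negative multiple of $\varphi$ with $\Theta(v)-\Theta(0)=1$. Finally, $\partial_t\Rc_t(0)|_{t=0}=-\chi$ and $\chi(h)>0$. This gives \eqref{eq:signs}.
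\end{proof}

\subsection{Finite approximations}

Stopping the construction after $n$ steps deletes infinitely many holes. We now show that, seen from a slightly larger scale, this is a small perturbation in $\Bc$.

\begin{lemma}\label{lem:entry}
For every $\eps>0$, there exists $M$ such that the following holds for all real $t$ close enough to $0$. There is a real activity $K_*$, depending on $t$, such that $\|K_*\|\le\eps$ and
\[
\theta_{k+M}(p_0+t)=\Theta_k(K_*;t,\dots,t)\quad\text{for all }k\ge0.
\]
\end{lemma}

\begin{proof}
We rescale so that the squares of level $k$ become cells. Using independent uniform variables, couple the holes $\omega$ of all levels $\ge1$ with parameter $p_0$, and the holes $\omega'$ of levels $1,\dots,M$ with parameter $p_0+t$. Let $1\le M_0<M$. A cell $T$ is \emph{good} if the following conditions hold.
\begin{enumerate}[(a)]
\item No chain of $\omega$ of level $>M_0$ joins $T$ to the boundary of the $3\times3$ block around $T$.
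\item For every strip $U$ with integer sides, any two squares with levels in $[0,M_0]$ that are joined by a chain of $\omega$ in $\wh T\cap U$ are joined by such a chain of level $\le M$.
\item In $\wh T$, the configurations $\omega$ and $\omega'$ agree at the levels $\le M$.
\end{enumerate}
The event that (a) fails for every $M_0$ is a tail event. Its probability is less than $1$ by Lemma~\ref{lem:dust}, so it is $0$. Condition (b) involves finitely many pairs of squares, and chains are finite. Choosing $M_0$ large, then $M$ large, and then $|t|$ small, we can thus make $\eps':=\Pb(T\text{ is not good})$ arbitrarily small.

Let $\wt\omega$ be equal to $\omega$ in the good cells, and to $\omega'$ in the others. We claim that $F$ takes the same value for $\wt\omega$ and for $\omega'$, whatever the larger holes are. By (c), we have $\omega'\subset\wt\omega$. Conversely, take a crossing chain for $\wt\omega$, and regard the outside of the top and bottom sides as larger holes. Consider a maximal subchain of level $>M_0$ that is not contained in $\omega'$. It has a hole in a good cell $T$, and $\wt\omega\subset\omega$ in $\wh T$ by (c). By (a), the subchain stays in $\wh T$. By (b) and (c), it can be replaced by a chain of $\omega'$. This proves the claim.

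For a set $I$ of cells, let $\omega^I$ be equal to $\wt\omega$ in the cells of $I$, and to $\omega$ elsewhere. Define
\[
K_*(P):=\sum_{I\subset P}(-1)^{|P\setminus I|}\,\mathrm{Law}\big(\omega^I\text{ in }\wh P\big).
\]
By inclusion--exclusion, $F(\wt\omega)$ is the sum, over the finite sets $P$ of cells, of $\sum_{I\subset P}(-1)^{|P\setminus I|}F(\omega^I)$. The modifications made in $P$ depend only on the variables in $\wh P$, so each term factorizes over the connected components of $P$. Thus the expectation of $F(\wt\omega)$ is given by \eqref{eq:exp} with $K=K_*$.

The alternating sum vanishes as soon as one cell of $P$ is good. Since $P$ contains at least $|P|/25$ cells whose blocks do not overlap, we get $\|K_*(P)\|\le2^{|P|}(\eps')^{|P|/25}$. As $\ell(P)\le C_0|P|$, this implies $\|K_*\|\le\eps$ when $\eps'$ is small.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:reg}}\label{sec:proof}

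Throughout this section, $p=p_0+t$. By Proposition~\ref{prop:rg} and Lemma~\ref{lem:entry},
\begin{equation}\label{eq:orbit}
\theta_{n+M}(p)=\Theta(K_n),\qquad K_n:=\Rc_t^n(K_*),
\end{equation}
as long as the orbit stays in the domain of $\Rc$.

\subsection{The leading eigenvalue}

\begin{lemma}\label{lem:lambda}
We have $\lambda\le1$. If $\lambda=1$, then $\theta_n(p_0)-\theta(p_0)\ge c/n$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Suppose that $\lambda\ge1$. Use the parameter $p_0+s$ at level $n+1$, and $p_0$ at all the other levels. The expectation of $F$ is then at most $\theta_n(p_0)$. It equals $\Theta(K^n)$, where $K^j:=\Rc_0^j(\Rc_s(0))$.

Take $s:=\eta/\sum_{j\le n}\lambda^j$, with $\eta>0$ small. We have $\|\Lc^j\|\le C\lambda^j$ and $\Rc_0(K)=\Lc K+O(\|K\|^2)$. By induction on $j\le n$, we get $\|K^j\|\le Cs\lambda^j$ and $\|K^j-\Lc^jK^0\|\le C\eta s\lambda^j$. For $\eta$ small and $n$ large, \eqref{eq:signs} then yields
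\[
\theta_n(p_0)-\theta(p_0)\ge\frac a2\,s\lambda^n=\frac{a\eta}2\cdot\frac{\lambda^n}{\sum_{j\le n}\lambda^j}.
\]
The left-hand side is non-increasing and tends to $0$. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:stable}
If $\lambda<1$, then $\theta$ is real-analytic near $p_0$, and $\theta_n(p_0)-\theta(p_0)$ decays exponentially. In particular, $\lambda(p_c)=1$.
\end{lemma}

\begin{proof}
For an equivalent norm, $\|\Lc\|<1$. So for small complex $t$, the map $\Rc_t$ is a uniform contraction of a small ball. Its fixed point $K(t)$ is holomorphic in $t$. By \eqref{eq:orbit}, $\theta_n(p)$ converges exponentially fast to $\Theta(K(t))$. The last claim holds because $\theta$ is discontinuous at $p_c$.
\end{proof}

\subsection{Reduction to one variable}

We now assume that $\lambda=1$. Write $K=xv+W$, where $W$ belongs to the complementary spectral subspace of $\Lc$. We choose an equivalent norm for which $\Lc$ has norm $\rho<1$ on this subspace.

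By the implicit function theorem, there is a holomorphic function $w(x,t)=O(x^2+|t|)$ such that $\Rc_t(xv+w(x,t))$ has second component $w(x,t)$. We denote its first component by $x+G(x,t)$. The function $G$ is real-analytic, and by \eqref{eq:signs},
\begin{equation}\label{eq:G}
G(x,t)=G(x,0)+t\big(a+O(|x|+|t|)\big),\qquad G(x,0)=O(x^2).
\end{equation}

Write $K_n=x_nv+w(x_n,t)+Y_n$ and $G_n:=G(x_n,t)$. Suppose that $|x_n|$, $|t|$ and $\|Y_n\|$ are at most some small $\eps$. The derivative of $\Rc_t$ differs from $\Lc$ by $O(\eps)$, and $\partial_xw$ and $\partial_xG$ are $O(\eps)$. Hence
\begin{align}
x_{n+1}-x_n&=G_n+O(\eps)\|Y_n\|,\label{eq:x}\\
\|Y_{n+1}\|&\le(\rho+O(\eps))\|Y_n\|+O(\eps)|x_{n+1}-x_n|,\label{eq:Y}\\
|G_{n+1}-G_n|&\le O(\eps)|x_{n+1}-x_n|,\label{eq:Gn}\\
\theta_{n+M}(p)-\theta(p_0)&=x_n+O(x_n^2+|t|+\|Y_n\|).\label{eq:obs}
\end{align}
We call the time $n$ \emph{slow} if $\|Y_n\|\le|G_n|$, and \emph{fast} otherwise. For $\eps$ small, the estimates \eqref{eq:x}--\eqref{eq:Gn} have the following consequences.
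\begin{itemize}
\item If $n$ is fast, then $|x_{n+1}-x_n|\le2\|Y_n\|$ and $\|Y_{n+1}\|\le\rho_1\|Y_n\|$, where $\rho_1:=(1+\rho)/2$.
\item If $n$ is slow, then so is $n+1$, and
\begin{equation}\label{eq:slow}
x_{n+1}-x_n=G_n\big(1+O(|x_n|+|t|)\big),\qquad G_{n+1}=G_n\big(1+O(|x_n|+|t|)\big).
\end{equation}
\end{itemize}

We apply Lemma~\ref{lem:entry} so that $\|K_*\|$ and $|t|$ are at most $\eps_1$, with $\eps_1$ much smaller than $\eps$. The fast times form an initial interval, during which $x_n$ moves by $O(\eps_1)$. As long as $|x_n|\le\eps$, we have $\|Y_n\|=O(x_n^2+\eps_1)$, so the error term in \eqref{eq:obs} is $O(x_n^2+\eps_1)$. Since $G$ does not depend on $\eps$ or $\eps_1$, we are free to decrease these constants once $G$ is known.

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Let $\Sc:=\{p_0\in[p_c,1):\lambda(p_0)=1\}$. By Lemmas~\ref{lem:lambda} and~\ref{lem:stable}, the set $\Sc$ contains $p_c$, and the first assertion of the theorem holds. Let now $p_0\in\Sc$ and $t\ge0$.

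By monotonicity, $\theta(p_0)\le\theta_{n+M}(p)\le\theta_M(p)=\theta(p_0)+O(\eps_1)$. So \eqref{eq:obs} shows by induction that $x_n=O(\eps_1)$ for all $n$. Either all times are fast, or $x_n$ is eventually monotone by \eqref{eq:slow}. In both cases, $x_n$ converges to a zero $x(t)$ of $G(\cdot,t)$, and $Y_n\to0$. Hence
\begin{equation}\label{eq:limit}
\theta(p)=\Theta\big(x(t)v+w(x(t),t)\big)=\theta(p_0)+x(t)+O(x(t)^2+t).
\end{equation}

\textbf{Case $t=0$}. Equation \eqref{eq:limit} gives $x(0)=0$. If all times were fast, then $\theta_n(p_0)$ would converge exponentially fast, contradicting Lemma~\ref{lem:lambda}. So all large times are slow, and $\theta_{n+M}(p_0)-\theta(p_0)=x_n(1+O(x_n))$. By the same lemma, $x_n>0$. Thus $x_n$ decreases to $0$, and $G(x_n,0)<0$. Since $G$ is analytic, there are an integer $r\ge2$ and $b>0$ such that
\begin{equation}\label{eq:r}
G(x,0)=-bx^r(1+O(x)).
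\end{equation}
By \eqref{eq:slow}, $x_{n+1}^{1-r}-x_n^{1-r}\to(r-1)b$. This proves (ii) at $p_0$, with $A_2=((r-1)b)^{-1/(r-1)}$.

\textbf{Case $t>0$}. By \eqref{eq:G} and \eqref{eq:r}, the zeros of $G$ near the origin form an analytic curve $t=(b/a)x^r(1+O(x))$. In particular, $|x(t)|$ is of order $t^{1/r}$. Since $\theta(p)\ge\theta(p_0)$, \eqref{eq:limit} forces $x(t)>0$. On the positive branch, $x$ is a convergent power series in $t^{1/r}$, with leading term $(at/b)^{1/r}$. By \eqref{eq:limit}, (i) holds at $p_0$, with $A_1=(a/b)^{1/r}$.

It follows that $\Sc$ is exactly the set of points of $[p_c,1)$ at which $\theta$ is not analytic, so it is relatively closed. Each of its points is the left endpoint of an open interval that avoids $\Sc$, so it is countable.
\end{proof}

\subsection{Below the threshold}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We take $p_0=p_c$. Items (i) and (ii) have just been proved. Let $t<0$.

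We first show that $r$ is even. Since $\theta_{n+M}(p)\le\theta_M(p)$, we have $x_n\le O(\eps_1)$, so the orbit can leave $\{|x|\le\eps\}$ only through the negative side. If $r$ were odd, then $G(\cdot,t)$ would be positive on $[-\eps,-\eps/2]$ for small $|t|$. The steps of $x_n$ are $O(\eps^2+\eps_1)$, and it can enter this interval only at a slow time. By \eqref{eq:slow}, it could not cross it. This would give $\theta(p)\ge\theta(p_c)-O(\eps)>0$, which is impossible for $p<p_c$. Hence $r$ is even, and by \eqref{eq:G} and \eqref{eq:r},
\begin{equation}\label{eq:neck}
-G(x,t)=(a|t|+bx^r)\big(1+O(|x|+|t|)\big).
\end{equation}

Next, we check that the orbit becomes slow while $x_n$ is still positive. Fix a large integer $n_1$. By Lemma~\ref{lem:lambda} and the continuity of $\theta_{n_1+M}$, for $|t|$ small we have
\begin{equation}\label{eq:n1}
\theta_{n_1+M}(p)-\theta(p_c)\ge c/(n_1+M).
\end{equation}
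In particular, the orbit stays in the neighborhood up to time $n_1$. If $n_1$ were fast, we would have $|G_{n_1}|<\|Y_{n_1}\|\le\rho_1^{n_1}$, and thus $|x_{n_1}|\le C\rho_1^{n_1/r}$ by \eqref{eq:neck}. For $n_1$ large and then $|t|$ small, this contradicts \eqref{eq:obs} and \eqref{eq:n1}. So $n_1$ is slow, and the same two estimates show that $x_{n_1}\ge\eta_0$ for some $\eta_0>0$ that does not depend on $t$.

After time $n_1$, the sequence $x_n$ decreases according to \eqref{eq:slow}, and $\theta_{n+M}(p)-\theta(p_c)=x_n+O(x_n^2+|t|)$. Let $\delta\le\eps/4$. For $|t|$ small, the time $n_\delta(p)-M$ is reached when $x_n\in[-2\delta,-\delta/2]$. Fix $0<\eta<\min(\eta_0,\delta/2)$. By \eqref{eq:neck}, the number of steps spent in $\{\eta\le|x|\le\eps\}$ is bounded uniformly in $t$. By \eqref{eq:slow} and \eqref{eq:neck}, the number of steps spent in $[-\eta,\eta]$ is
\[
(1+O(\eta))\int_{-\eta}^{\eta}\frac{dx}{a|t|+bx^r}+O(1).
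\]
As $t\uparrow0$, the integral is equivalent to the integral over $\Rb$, which equals $A_3|t|^{-(r-1)/r}$ with
\[
A_3=\frac{2\pi}{r\sin(\pi/r)}\,a^{-(r-1)/r}\,b^{-1/r}.
\]
Letting $\eta\to0$ proves (iii). Finally, $A_3A_1^{r-1}=2\pi/(rb\sin(\pi/r))$ and $A_2^{r-1}=1/((r-1)b)$, which gives (iv).
\end{proof}

\end{document}
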